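\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\BC{\mathbb C}\def\BN{\mathbb N}\def\BQ{\mathbb Q}\def\BR{\mathbb R}\def\BZ{\mathbb Z}\def\BV{\mathbb V}
\def\cS{\mathscr S}\def\cP{\mathcal P}\def\cW{\mathcal W}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cM{\mathcal M}\def\cO{\mathcal O}
\def\ii{\mathrm i}\def\ot{\otimes}\def\sW{\mathsf W}
\DeclareMathOperator{\Sk}{Sk}\DeclareMathOperator{\Rep}{Rep}\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Tor}{Tor}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Stated skein modules and Langlands duality}
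\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Langlands duality conjecture of Ben-Zvi, Gunningham, Jordan and Safronov for skein modules. For every complex semisimple group $G$, every closed oriented 3-manifold $M$ and every parameter $\tau\in\BC\setminus\BQ$, the $G$-skein module of $M$ at $\tau$ is isomorphic to the skein module of the dual group at $-1/\tau$. It follows that the dimension of a skein module is the same at all quantum parameters that are not roots of 1. This applies in particular to the Kauffman bracket skein module.

The proof starts from the description of the skein module of a Heegaard splitting as a tensor product of stated skein modules. We construct a space of distributions on which the stated skein algebras of a surface for $G$ and for its dual both act. Tensoring with it turns the module of a handlebody for one group into the module of the same handlebody for the other.
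\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Skein modules and Langlands duality}
Let $G$ be a connected complex semisimple group and $M$ a closed connected oriented 3-manifold. The skein module $\Sk_{G,\tau}(M)$ is the $\BC$-vector space spanned by ribbon graphs in $M$, colored by representations of the quantum group of $G$ at $q=e^{\ii\pi\tau}$, modulo the relations that hold in a ball. For $G=SL_2$ it is isomorphic to the Kauffman bracket skein module at $q^{1/2}$ \cite{Bar}. Gunningham, Jordan and Safronov \cite{GJS} proved that it is finite dimensional for generic $q$. Its dimension is known for few manifolds.

Motivated by $S$-duality in gauge theory, Ben-Zvi, Gunningham, Jordan and Safronov conjectured that the generic skein modules of $G$ and of its Langlands dual group $G^\vee$ are isomorphic \cite[Conjecture 1.1]{Jor}. The conjecture has been checked for some special families of manifolds and groups by computing both sides; see \cite{Jor}. Our main result proves it in general, and for all parameters that are not roots of 1.

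\begin{thm}[See Theorem \ref{thm.main}]\label{thm.1}
For every $G$, every $M$ and every $\tau\in\BC\setminus\BQ$,
$$\Sk_{G,\tau}(M)\cong\Sk_{G^\vee,-1/\tau}(M).$$
\end{thm}

Here the two quantum groups are defined using dual invariant forms. If instead both are normalized so that short roots have squared length 2, the dual parameter of a simple group is $-1/(n_G\tau)$, where $n_G$ is the lacing number.

\subsection{Independence of the quantum parameter}
The map $\tau\mapsto-1/\tau$ is not algebraic in $q$. By combining Theorem \ref{thm.1} with the six exponentials theorem we obtain a statement about a single group.

\begin{thm}[See Theorem \ref{thm.const}]\label{thm.2}
The dimension of $\Sk_{G,\tau}(M)$ is finite and is the same for all $\tau\in\BC\setminus\BQ$. It is also the same for $G$ and $G^\vee$.
\end{thm}

In particular the Kauffman bracket skein module of $M$ has its generic dimension at every non-zero complex number that is not a root of 1. Theorem \ref{thm.2} confirms the expectation stated in \cite[Remark 1.2]{Jor}. For $SL_2$, finiteness at all such parameters was asked in \cite{BD} and proved by Belletti \cite{Bel}, who notes that his bound leaves the independence open.

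\subsection{Heegaard splittings and the modular double}
Costantino and L\^e \cite{CL} showed that stated skein modules form a TQFT with values in algebras and bimodules. In particular a Heegaard splitting presents the skein module as a tensor product
$$N^r_G(H_1)\ot_{\cS_G}N_G(H_2)$$
of a right and a left handlebody module over the stated skein algebra $\cS_G$ of a surface. For general $G$ this formula is proved in \cite{GJS}. We write $\tilde\cS_{G^\vee}$ and $\tilde N_{G^\vee}$ for the same objects attached to $G^\vee$ and $1/\tau$. Fix a spin structure on the surface, and twist the products as in Subsection \ref{sec.form}; the twist does not change the tensor product.

\begin{thm}[See Theorem \ref{thm.dual}]\label{thm.3}
Let $\tau\notin\BQ\cup(-\infty,0]$ and $n=g\dim G$, where $g$ is the genus. There is a right module $\cD$ over $\cS_G\ot\tilde\cS_{G^\vee}$ such that, for every handlebody $H$ over which the spin structure extends,
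$$\cD\ot^L_{\cS_G}N_G(H)\cong\tilde N^r_{G^\vee}(H)[n],\qquad
\cD\ot^L_{\tilde\cS_{G^\vee}}\tilde N_{G^\vee}(H)\cong N^r_G(H)[n].$$
\end{thm}

Theorem \ref{thm.1} follows by tensoring $\cD$ with $N_G(H_1)$ and $\tilde N_{G^\vee}(H_2)$ in the two possible orders. The mechanism can be seen in one variable. Let $b^2=\tau$. The distributions killed by $e^{2\pi bz}-1$ are the delta functions at the points of $\ii b^{-1}\BZ$, and they form a simple module over the quantum torus generated by $e^{2\pi z/b}$ and the shift by $\ii/b$.

To use this we embed the two skein algebras in quantum tori with dual lattices (Section \ref{sec.seeds}). We then construct $\cD$ and show that it does not depend on the embedding (Section \ref{sec.analysis}). Finally we show that a handlebody module can be recognized from its localization to a single quantum torus (Section \ref{sec.handle}).

The modular double is due to Faddeev \cite{Fad}. Its use for surfaces goes back to quantum Teichm\"uller theory \cite{Kas}, and its connection with Langlands duality is discussed in \cite{Tes,FG2,GS}. The space whose dual is $\cD$ is a version of the Schwartz space of Fock and Goncharov \cite{FG2}; we prove the properties that we need, for complex $b$. Our seeds are skein-theoretic versions of those of Fock--Goncharov \cite{FG1} and Goncharov--Shen \cite{GS}. The idea of cutting a skein algebra by inverting arcs appears in \cite{Mul,JLSS,LY}. We do not address the bigraded refinement of the conjecture in \cite{Jor}, and we do not claim that the isomorphism is independent of the Heegaard splitting.

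\section{Stated skein modules}

Throughout the paper $\Lambda$ is the weight lattice of $G$, so that $Q\subset\Lambda\subset P$ with $Q$ the root lattice and $P$ the full weight lattice. The simple roots and fundamental weights are $\alpha_i$ and $\varpi_i$, $1\le i\le r$. The longest element $w_0$ of the Weyl group has length $m$, and $-w_0\alpha_i=\alpha_{i^*}$.

Fix a rational positive definite invariant form $(\,,)$ and put $d_i=(\alpha_i,\alpha_i)/2$. We realize the root datum of $G^\vee$ in the same Euclidean space. Its simple roots are $\alpha_i/d_i$, its fundamental weights are $\varpi_i/d_i$, and its lattices $Q^\vee\subset\Lambda^\vee\subset P^\vee$ are dual to $P\supset\Lambda\supset Q$.

\subsection{Quantum groups}
Let $\tau\in\BC\setminus\BQ$ and $q^a=e^{\ii\pi\tau a}$ for $a\in\BQ$. The ribbon category $\Rep_\tau(G)$ consists of the finite dimensional modules with weights in $\Lambda$ over the quantum group $U_q$ with $q_i=q^{d_i}$. The simple modules are $V_\lambda$, with highest weight vectors $v_\lambda$. A \emph{unit} is a scalar $\pm q^a$. A tilde marks the objects attached to $G^\vee$ and $1/\tau$.

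We use two standard facts \cite{Lus,BZ,EV}.
\begin{itemize}
\item[(R)] The $R$-matrix is triangular. It acts on $\xi\ot\xi'$ as the scalar $q^{(\wt\xi,\wt\xi')}$ if $\xi$ is a highest weight vector, if $\xi'$ is a lowest weight vector, or if $\xi,\xi'$ are extremal vectors of weights $w\lambda,w'\mu$ with $w\le w'$ in the weak order.
\item[(E)] The expectation value $\phi\mapsto(1\ot v_\mu^*\ot1)\phi(v_\lambda)$ embeds $\Hom(V_\lambda,U\ot V_\mu\ot U')$ into the weight space $(U\ot U')_{\lambda-\mu}$. It is onto if $U$ or $U'$ is trivial and $\lambda$ is large. Equivalently, the product of a lowest and a highest weight vector generates a tensor product of two simple modules, and any weight vector of any module is the image of such a product under a morphism. The last statement also holds for Lusztig's integral forms.
\end{itemize}

\subsection{Heegaard splittings}
Let $\Sigma$ be a compact oriented surface of genus $g\ge1$ with one boundary component. Fix an interval in $\partial\Sigma$, called the \emph{gate}. A stated diagram is a colored ribbon graph in $\Sigma\times(-1,1)$ whose ends lie over the gate at distinct heights and carry states, that is, vectors in their colors. The \emph{stated skein algebra} $\cS_G$ is spanned by these, modulo the local relations and the rule that a morphism pushed into the gate acts on the states. It is the internal skein algebra of \cite{GJS}; see \cite{Hai,BFR}.

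Let $H$ be a handlebody whose boundary is $\Sigma$ together with a disk. Attaching $H$ below $\Sigma$ gives a left module $N_G(H)$. Attaching its mirror image above $\Sigma$ gives a right module $N_G^r(H)$. Both are generated by the empty diagram $\emptyset$.

A simple loop based at the gate, colored by $V$ and given all states, defines an invertible matrix in $\mathrm{End}(V)\ot\cS_G$. Let $a_j,b_j$ be a standard system of such loops, with the $a_j$ bounding disks in $H$.

\begin{theorem}[\cite{GJS,BBJ}]\label{thm.GJS}
(a) If $M$ is obtained by attaching $H_2$ below $\Sigma$ and the mirror image of $H_1$ above, then $\Sk_{G,\tau}(M)\cong N^r_G(H_1)\ot_{\cS_G}N_G(H_2)$.

(b) The matrices $A,B$ of $a_j,b_j$ satisfy
\begin{equation}\label{eq.AB}
R_{21}B_1R_{12}A_2=A_2R_{21}B_1R_{21}^{-1}.
\end{equation}
Matrices of different handles commute after conjugation by an $R$-matrix.

(c) $N_G(H)$ is the quotient of $\cS_G$ by the left ideal generated by the entries of the matrices $A-1$ of all the $a_j$. As a vector space it is $\cO_q(G)^{\ot g}$, where a product of matrix coefficients corresponds to a diagram with one strand through each handle.
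\end{theorem}

For the simply connected cover of $G$ we write simply $\cS$ and $N(H)$. The algebra $\cS$ is a domain: the filtration argument of \cite{BFR} applies whenever $q$ is not a root of 1. It has two gradings, by the total weight $\wt\in Q$ of the states and by the class $\deg\in H_1(\Sigma;P/Q)$ of the graph. The subalgebra $\cS_G$ is the part with degrees in $H_1(\Sigma;\Lambda/Q)$, and $N_G(H)=\cS_G\emptyset\subset N(H)$.

\subsection{Pointed diagrams}
Choose two points $p_-,p_+$ on the gate, ordered so that in (R) the first factor is the end nearer to $p_+$. A diagram is \emph{pointed} if each end either lies near $p_+$ and carries a highest weight vector, or lies near $p_-$ and carries a lowest weight vector.

By (R), exchanging the heights of two ends multiplies a pointed diagram by a power of $q$. We normalize diagrams by taking, for each pair of ends, the geometric mean of the two orders. Disjoint pointed diagrams then satisfy $DD'=q^{2\omega_0(D,D')}D'D$, where
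\begin{equation}\label{eq.omega}
\omega_0(D,D')=\frac12\sum_{u\in\partial D,\ u'\in\partial D'}\sgn(u,u')\,(\nu_u,\nu_{u'}).
\end{equation}
Here $\nu_u$ is the weight of the state at $u$, and $\sgn(u,u')=\pm1$ records the order of $u$ and $u'$ along the gate.

An \emph{edge} is an embedded arc with endpoints in $\{p_\pm\}$. There are two boundary edges, $\kappa_0$ along the gate and $\kappa_\partial$. An oriented edge $\gamma$ colored by $V_\lambda$ is a pointed diagram $x_\lambda(\gamma)$. Up to powers of $q$ it is multiplicative in $\lambda$, and $x_\lambda(\kappa_0)$ is a unit.

\begin{lemma}\label{lem.edge}
Pointed diagrams span $\cS$. If $D$ is pointed and $\lambda$ is large, then $x_\lambda(\gamma)D$ is a linear combination of pointed diagrams that miss $\gamma$ and agree with $D$ outside a neighborhood of $\gamma$.
\end{lemma}
\begin{proof}
By (E) any end can be replaced by a vertex with two ends, carrying a lowest and a highest weight vector. Slide these to $p_-$ and $p_+$.

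For the second claim, fuse the strands of $D$ that cross $\gamma$ into one strand colored by $U$. The crossing is a morphism $V_\lambda\to U\ot V_\lambda\ot U^*$. Consider the composites
$$V_\lambda\to V_a\ot V_c\xrightarrow{\ \phi\ot\psi\ }U\ot V_{a'}\ot V_{c'}\ot U^*\to U\ot V_\lambda\ot U^*,$$
where $a+c=a'+c'=\lambda$ and the outer maps are the Cartan embedding and projection. The expectation value of such a composite is the tensor product of those of $\phi$ and $\psi$. By (E), for large $\lambda$ the crossing is a linear combination of these composites. Push the two outer maps into the gate. What remains is a pointed diagram with $\phi$ on one side of $\gamma$ and $\psi$ on the other.
\end{proof}

Diagrams that miss $\gamma$ commute with $x_\lambda(\gamma)$ up to powers of $q$. So the elements $x_\lambda(\gamma)$ satisfy the Ore condition and can be inverted.

\subsection{Polygons}
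For a polygon $\Pi$ let $\cP(\Pi)$ be the algebra of diagrams in $\Pi$ that end at the vertices with simple colors, where ends at the same vertex may be merged by the Cartan projection. It is graded by a dominant weight at each vertex, and its graded pieces are the spaces $\Hom(\mathbf 1,V_{\lambda_1}\ot\dots\ot V_{\lambda_k})$.

If $\Pi$ is a piece of $\Sigma$ cut along edges, there is a natural map $\cP(\Pi)\to\cS$. It is multiplicative up to powers of $q$ determined by the multidegrees. Hence every homogeneous identity in $\cP(\Pi)$ gives one in $\cS$.

Let $\Pi$ be a quadrilateral, and call its left and right sides the \emph{bases}. Regard each base as a gate, with a \emph{highest} vertex playing the role of $p_+$ and a \emph{lowest} vertex playing the role of $p_-$. We draw $\Pi$ so that the highest vertices are at the top left and the bottom right.

Inserting the states gives a map from $\cP(\Pi)$ to the stated skein algebra of the bigon, which is the quantized coordinate ring $\cO_q$ of the simply connected group. By (R) this map is multiplicative up to powers of $q$, and it sends the bases to units. By (E) it is onto, and injective in each multidegree.

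So once the bases are inverted, every homogeneous element of $\cO_q$ has a unique \emph{lift} of degree zero at the two lowest vertices. Its degrees at the highest vertices are the total weights of its states on the two gates. Lifting preserves commutation exponents, and the lifts together with the bases generate the localized algebra.

\section{Seeds}\label{sec.seeds}

\subsection{Quadrilaterals and triangles}
Choose reduced words $(i_1,\dots,i_m)$ and $(j_1,\dots,j_m)$ for $w_0$, with partial products $w_k$ and $w'_l$. Consider the arc from the left base to the right base, colored by $V_\lambda$, whose states are the extremal vectors of weights $w_k\lambda$ in $V_\lambda$ and $-w'_l\lambda$ in $V_\lambda^*$. In $\cO_q$ it is a unit multiple of the quantum minor $\Delta_{w_0w_k\lambda,\,w'_l\lambda}$. Let $x_\lambda(k,l)$ be its lift, and $x_i(k,l)=x_{\varpi_i}(k,l)$. We call the latter a variable of type $i$.

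The indices $k,l$ run from the top of $\Pi$ to the bottom. Up to the bases, $(0,0)$ and $(m,m)$ give the top and bottom sides, while $(m,0)$ and $(0,m)$ give the diagonals.

Collapsing the top side gives a triangle with two bases, and a surjection from $\cP(\Pi)$ onto its algebra. A diagram in the triangle with ends at only two vertices vanishes unless its two colors are dual. Hence the surjection kills the matrix coefficients that generate the ideal of a Borel subgroup $B$, and the lifts factor through $\cO_q(B)$.

For a triangle we always take $j_l=i_{m+1-l}$. The minors with $k+l=m$ are then diagonal, and their lifts are monomials in the bases.

A \emph{path} is a monotone lattice path ending at $(m,m)$. It starts at $(0,0)$ for a quadrilateral, and on the line $k+l=m$ for a triangle. Its variables are the $x_i(k,l)$ with $(k,l)$ on the path. Those at the two ends of the path are \emph{frozen}. We use the following form of the theorem that the quantum double Bruhat cells $G^{w_0,w_0}$ and $G^{w_0,e}$ are quantum upper cluster algebras.

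\begin{theorem}[\cite{BZ,GY}]\label{thm.GY}
(a) The variables of a path commute up to powers of $q$, and every element of $\cO_q$, respectively $\cO_q(B)$, is a Laurent polynomial in them.

(b) For each non-frozen variable $x$ of type $i$ there is a Laurent monomial $x^X$, of weight zero on both gates, which commutes with the other variables and satisfies $x^Xx=q^{2d_i}xx^X$.

(c) Suppose two paths differ by the square with corners $(k,l)$ and $(k+1,l+1)$. If $i_{k+1}\ne j_{l+1}$ they have the same variables. If $i_{k+1}=j_{l+1}=i$ they are related by the \emph{mutation}
\begin{equation}\label{eq.T}
x_i(k+1,l)\,x_i(k,l+1)=c_1\,x_i(k,l)\,x_i(k+1,l+1)+c_2\,x_{2\varpi_i-\alpha_i}(k,l),
\end{equation}
where $c_1,c_2$ are units. The ratio of the two terms is a multiple of $x^{\pm X}$.
\end{theorem}

The seeds are constructed in \cite{BZ}, and (a) is proved in \cite{GY} for a path along two sides of the square. Equation \eqref{eq.T} is the quantum form of the determinantal identity of \cite{FZ}; see \cite{GLS}. It is the exchange relation of the seed, so (a) passes to the other paths. Moving the starting point of a path along the line $k+l=m$ changes only the frozen variables, by monomials in the bases.

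\subsection{Seeds of the surface}
\begin{definition}
A \emph{seed} is a decomposition of $\Sigma$ along edges into triangles and quadrilaterals, with bases, words and a path in each piece. Its variables are the $x_{\varpi_i}(\gamma)$ for its edges $\gamma\ne\kappa_0$ and the non-frozen variables of its paths. We identify two seeds if their variables agree up to monomials in the edges that bound the pieces.
\end{definition}

A triangulation has $4g$ triangles and $6g$ edges other than $\kappa_0$. So a seed has $6gr+4g(m-r)=2n$ variables, where $n=g\dim G$.

The variables of a straight path in a triangle are arcs from one vertex to the opposite side. They depend only on that side and on the word read along it from its highest vertex. We call these data a \emph{decoration} of the triangle. Theorem \ref{thm.GY} gives two sequences of mutations between decorated triangulations.
\begin{itemize}
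\item \emph{Flip.} The path through $(m,0)$ in a quadrilateral is the seed of two decorated triangles, whose distinguished sides are the bases. Moving it to the path through $(0,m)$ flips the diagonal, and each base keeps its word.
\item \emph{Rotation.} Moving one straight path of a triangle to the other moves the distinguished side to an adjacent one, and replaces the word $(i_k)$ by $(i_k^*)$.
\end{itemize}
We say that a word and its image under $*$ are in the same class.

\begin{lemma}\label{lem.connect}
A decorated triangulation is connected by mutations to some decoration of any other triangulation. It is connected to every decorated triangulation that has the same number of triangles in each class.
\end{lemma}
\begin{proof}
Rotation has order 3 on sides and order at most 2 on words, so it reaches every decoration in a class. After rotations, any interior edge can therefore be flipped, and any two triangulations are related by flips. Flipping a quadrilateral using one pair of opposite sides as bases, and flipping back using the other pair, exchanges the classes of its two triangles. These exchanges generate all permutations.
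\end{proof}

\begin{lemma}\label{lem.laurent}
The variables of a seed are non-zero. Every element of $\cS$ becomes a polynomial in them after multiplication by a monomial.
\end{lemma}
\begin{proof}
The edge variables have non-zero top Peter--Weyl components. Once the sides of a piece are inverted, each of its variables generates the unit ideal, because a quantum double Bruhat cell has no non-zero proper homogeneous ideal \cite[Chapter 10]{Jos}. So no variable is zero. The second claim follows from Lemma \ref{lem.edge}, applied to all edges, and Theorem \ref{thm.GY}(a).
\end{proof}

\subsection{Dual lattices}\label{sec.form}
Let $L$ be the free abelian group on the variables of a seed and $\BV=L\ot\BR$. The gradings $\wt$ and $\deg$ are defined on $L$. Let $L_G$ be the sublattice with degrees in $H_1(\Sigma;\Lambda/Q)$.

Every variable is an arc. If it ends on a base, slide that end along the base to the highest vertex. The arcs of a seed are then disjoint, and by (R) they commute according to \eqref{eq.omega}. Here an end of degree $\nu$ is given the weight $\nu$ at $p_+$ and $w_0\nu$ at $p_-$. For an arc colored by $V_\lambda$ the two weights are $w\lambda$ and $-w'\lambda$, with Weyl group elements $w,w'$ that do not depend on $\lambda$.

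The same combinatorial data define a seed for $G^\vee$, with lattice $\tilde L$. We embed $\tilde L$ in $\BV$ by sending a variable of type $i$ to $1/d_i$ times the corresponding basis vector of $L$. By the previous paragraph both commutation forms are restrictions of one form $\omega_0$ on $\BV$.

Define a bilinear form $\mathsf e$ by
$$\mathsf e(\alpha_i,\alpha_j)=(\alpha_i,\alpha_j)\ \ (i<j),\qquad \mathsf e(\alpha_i,\alpha_i)=d_i,\qquad \mathsf e(\alpha_i,\alpha_j)=0\ \ (i>j).$$
It is integral on $Q\times Q^\vee$ and on $Q^\vee\times Q$, and $\sigma=\frac12(\,,)-\mathsf e$ is skew.

\emph{From now on we replace the product $ab$ in $\cS$ by $q^{\sigma(\wt a,\wt b)}ab$.} We twist the handlebody modules and the dual objects in the same way. A similar correction of signs appears in \cite{FI}. Since everything is graded by $\wt$, the twist does not change the tensor product in Theorem \ref{thm.GJS}, nor the corresponding $\Tor$ groups. The commutation form becomes
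\begin{equation}\label{eq.omega2}
\omega(v,v')=\omega_0(v,v')+\sigma(\wt v,\wt v')=\sum_{\sgn(u,u')=1}(\nu_u,\nu_{u'})-\mathsf e(\wt v,\wt v').
\end{equation}

For a mutation of type $i$, order the two terms on the right of \eqref{eq.T} so that the first divided by the second has the exponent $X$ of Theorem \ref{thm.GY}(b). Let $Y$ be the exponent of the old variable divided by the second term. Then $\omega(X,Y)=d_i$, and $X$ is orthogonal to the other variables.

We identify the lattices of the two seeds by sending the new variable to $-Y$. This preserves $\omega$, $\deg$ and $\wt$. Since \eqref{eq.T} is linear in $\varpi_i$ and $\alpha_i$, the dual mutation has the vectors $X/d_i$ and $Y/d_i$, and it induces the same identification of $\BV$.

\begin{proposition}\label{prop.dual}
The form $\omega$ is non-degenerate. For $v\in L$ and $v'\in\tilde L$, the class of $\omega(v,v')$ in $\BQ/\BZ$ is, up to sign, the intersection pairing of $\deg v$ and $\deg v'$. The lattices $L_G$ and $\tilde L_{G^\vee}$ are dual to each other.
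\end{proposition}
\begin{proof}
The last term of \eqref{eq.omega2} is an integer. The sum depends modulo $\BZ$ only on the classes of the weights in $P/Q$ and $P^\vee/Q^\vee$. For two disjoint arcs it counts the intersections created by closing them up along the gate. This proves the second claim.

In particular the sublattice $L_0\subset L$ of degree zero pairs integrally with $\tilde L$. We show that every integral functional $f$ on $\tilde L$ is the pairing with an element of $L_0$. We may assume that the seed is a decorated triangulation. We subtract elements of $L_0$ from $f$ in three steps.

By \eqref{eq.omega2}, a vector $v$ pairs with the dual variables on $\kappa_\partial$ as $\wt v$ pairs with the fundamental coweights, up to sign. The algebra $\cS$ has elements of degree zero and any weight in $Q$, so by Lemma \ref{lem.laurent} the same is true of $L_0$. Hence we can make $f$ vanish on $\kappa_\partial$.

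Next take an interior edge $\gamma$. Rotate the two adjacent triangles so that $\gamma$ is the diagonal of a quadrilateral seed; this does not change any edge variable. The vectors $X$ of Theorem \ref{thm.GY}(b) have degree zero at each vertex of the quadrilateral. So they lie in $L_0$ and are orthogonal to all variables outside it. Using them we make $f$ vanish on $\gamma$ without changing it on the other edges.

Finally, the vectors $X$ of the original triangles let us make $f$ vanish on the remaining variables.

Thus $\omega$ is non-degenerate and $L_0$ is dual to $\tilde L$. A vector that pairs integrally with $L_G$ therefore lies in $\tilde L$. The edges show that $\deg$ is onto, and the intersection pairing is perfect. So the dual of $L_G$ is $\tilde L_{G^\vee}$.
\end{proof}

Let $T_s$ be the quantum torus of a seed $s$, with basis $x^v$, $v\in L$, and product $x^vx^{v'}=q^{\omega(v,v')}x^{v+v'}$. It is simple by Proposition \ref{prop.dual}. Since $\cS$ is a domain, Lemma \ref{lem.laurent} gives an embedding
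$$\cS\subset T_s,$$
under which $T_s$ is the localization of $\cS$ at the variables. The variables may be inverted one at a time, starting with the edges. Likewise $\cS_G$ localizes to the torus $T_{s,G}$ with lattice $L_G$.

\subsection{Normalization}
So far the variables are defined up to units.

\begin{proposition}\label{prop.norm}
Fix a spin structure on $\Sigma$. The variables can be normalized, independently of the seed in which they occur, so that $x_\lambda(\kappa_0)=1$ and the following hold.

(a) In every mutation the new variable equals $x^{-Y}+x^{X-Y}$.

(b) Suppose the spin structure extends over $H$. Let $\kappa,\kappa'$ be edges from $p_-$ to $p_+$ which bound a bigon with one hole, and suppose the hole bounds a disk in $H$. Then $x_\lambda(\kappa)$ and $x_\lambda(\kappa')$ act equally on $\emptyset$, in $N(H)$ and in $N^r(H)$.
\end{proposition}
\begin{proof}
We may treat $q$ as a variable and specialize afterwards. Lusztig's bar involution, with the quasi-$R$-matrix as tensor structure, is a semilinear monoidal autoequivalence that inverts the braiding and preserves the Cartan projections \cite{Lus}. It induces a semilinear anti-automorphism of each $\cP(\Pi)$, compatible with inclusions and collapses of polygons.

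This map preserves each variable up to a unit, because it preserves the integral forms, whose extremal weight spaces are free of rank one. The unit is a power of $q$, since the map is the identity at $q=1$. So each variable has an invariant normalization, unique up to sign.

The normalized monomials $x^v$ are then invariant. In \eqref{eq.T} the new variable is therefore a combination of $x^{-Y}$ and $x^{X-Y}$ whose coefficients are invariant units, that is, signs. We rescale the lowest weight states at $p_-$ to make $x_\lambda(\kappa_0)=1$. It remains to choose the other signs.

At $q=1$ the algebra $\cS$ consists of the functions on the space of representations of $\pi_1(\Sigma)$. Give $\Sigma$ a hyperbolic structure with geodesic boundary and spikes at $p_\pm$. The spin structure lifts the holonomy to $SL_2(\BR)$ so that a simple closed curve has negative trace exactly when the spin structure bounds on it \cite{Nat}. Frame this local system at the gate by vectors representing the two spikes, and compose with the principal homomorphism. We get a real point $\mathbf p$.

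At $\mathbf p$, the holonomy between the bases of a quadrilateral is totally positive up to multiplication by the maximal torus on both sides. For a triangle the same holds in the Borel subgroup \cite{Lus2,FG1}. By \cite{FZ} all variables are non-zero at $\mathbf p$, and the two terms on the right of \eqref{eq.T} have the same sign there. Choose the signs so that all variables are positive at $\mathbf p$. This proves (a).

In (b), the stated arcs $\kappa$ and $\kappa'$ are isotopic in $H$, and their invariant normalizations involve the same power of $q$. So it suffices to show that they have the same sign at $\mathbf p$. Their values are equal powers of $\det(\xi,\eta)$ and $\det(\xi,h\eta)$, where $\xi,\eta\in\BR^2$ represent the spikes and $h$ is the holonomy around the hole. In the projective line, $\xi$ lies between $\eta$ and $h\eta$ in an interval bounded by the fixed points of $h$. If $h$ had positive trace the two determinants would have opposite signs. The spin structure bounds on the hole, so the trace is negative and the signs agree.
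\end{proof}

We use the same spin structure for $G$ and $G^\vee$.

\section{A module of distributions}\label{sec.analysis}

In this section $\tau=b^2$ with $\mathrm{Re}\,b>0$. Then also $\mathrm{Re}\,b^{-1}>0$.

\subsection{Definition}
The Schr\"odinger representation of $(\BV,\omega)$ on $L^2(\BR^n)$ attaches to each $v\in\BV$ a self-adjoint operator $\hat v$, with $[\hat v,\hat v']=\ii\omega(v,v')/2\pi$. For $v\in\BV\ot\BC$ put $\sW(v)=e^{2\pi\hat v}$. The common domain $\cE$ of these operators is the Fr\'echet space of entire functions on $\BC^n$ that decay faster than any exponential in each tube $|\mathrm{Im}\,z|\le h$. This description holds in any choice of Darboux coordinates.

The $\sW(v)$ act on $\cE$ and on its continuous antidual $\cE^\times\supset L^2$. So does $\psi(\hat v)$ for real $v$, when $\psi$ is entire and bounded on horizontal strips.

Given a seed $s$, let $T_s$ and $\tilde T_s$ act by
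$$x^v=\sW(bv),\qquad\tilde x^{v'}=\sW(v'/b).$$
Then $x^v\tilde x^{v'}=e^{2\pi\ii\omega(v,v')}\tilde x^{v'}x^v$. By Proposition \ref{prop.dual}, elements of $T_s$ and $\tilde T_s$ that are homogeneous for $\deg$ commute up to a scalar, and $T_{s,G}$ commutes with $\tilde T_{s,G^\vee}$.

Let $C\subset T_s$ and $\tilde C\subset\tilde T_s$ be $\deg$-graded subalgebras. Their products span an algebra $C\tilde C$. Define
$$\cW_s(C,\tilde C)=\{f\in L^2: af\in L^2\text{ for all }a\in C\tilde C\},$$
where $af$ is computed in $\cE^\times$. This is a Fr\'echet space with seminorms $\|af\|$, and a left $C\tilde C$-module. Let $\cD_s(C,\tilde C)$ be its continuous dual. It is a right module, spanned by the functionals $f\mapsto\langle af,\phi\rangle$ with $\phi\in L^2$.

We write $\cW_s$ and $\cD_s$ when $C=\cS$ and $\tilde C=\tilde\cS$. Note that $\cW_s(T_s,\tilde T_s)=\cE$.

\subsection{Localization}
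\begin{lemma}\label{lem.ore}
Let $x\in C$ be a monomial of $T_s$. Its powers form an Ore set in $C$, and the components of any $a\in C$ under conjugation by $x$ lie in $C[x^{-1}]$. Let $\xi$ be a vector in a $C$-module. If $x\xi=\xi$, then $x$ acts locally finitely and invertibly on $C\xi$. If $x\xi=0$, then it acts locally nilpotently.
\end{lemma}
\begin{proof}
In $T_s$ the element $a$ is a finite sum of eigenvectors for conjugation by $x$, with non-zero eigenvalues. So there is a relation $\sum_{j=0}^kc_jx^jax^{k-j}=0$ with $c_0c_k\ne0$. This gives the Ore conditions and the last two claims. The components of $a$ are linear combinations of the $x^jax^{-j}$.
\end{proof}

The next lemma says that inverting a variable and inverting its dual have the same effect on distributions.

\begin{lemma}\label{lem.loc}
Let $x=x^v\in C$ and $\tilde x=\tilde x^{v/d}\in\tilde C$ with $d>0$. Put $\cW=\cW_s(C,\tilde C)$ and $\cW_x=\cW_s(C[x^{-1}],\tilde C[\tilde x^{-1}])$, with duals $\cD$ and $\cD_x$.

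(a) Let $\psi$ be entire, and suppose $e^{-ct}\psi(t)$ is bounded on horizontal strips for every $c\ge0$. Then $\psi(\hat v)\cW\subset\cW_x$.

(b) Restriction induces isomorphisms $\cD[x^{-1}]\cong\cD_x\cong\cD[\tilde x^{-1}]$.
\end{lemma}
\begin{proof}
Write $t=\hat v$. Call an element $a$ homogeneous if $at=(t+\gamma)a$ for some $\gamma\in\BC$. Then $a\psi(t)=\psi(t+\gamma)a$. By Lemma \ref{lem.ore}, and since $q$ and $\tilde q$ are not roots of 1, every element of the localized algebra is a sum of terms
$$x^{-k}\tilde x^{-k}a=e^{-\beta t}a,\qquad a\in C\tilde C\text{ homogeneous},\quad\mathrm{Re}\,\beta\ge0.$$
Such a term sends $\psi(t)f$ to $e^{-\beta t}\psi(t+\gamma)af$. This is a bounded function of $t$ applied to a vector of $L^2$. This proves (a).

For (b) it suffices by symmetry to treat $x$, which acts invertibly on $\cD_x$. Consider a functional $f\mapsto\langle e^{-\beta t}af,\phi\rangle$ on $\cW_x$. For large $j$ we can write $e^{-\beta t}x^j=\psi_0(t)+\psi_1(t)x^{2j}$ on the real line, with $\psi_0,\psi_1$ bounded and measurable. So the functional extends to $\cW$ after multiplication by $x^j$. This proves surjectivity.

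For injectivity, let $\lambda\in\cD$ vanish on $\cW_x$. Put $\theta(t)=\pi^{-1/2}\int_t^\infty e^{-u^2}du$ and $\theta_R=\theta(t+R)$. By (a), $(1-\theta_R)\cW\subset\cW_x$. Hence $\lambda(x^jf)=\lambda(x^j\theta_Rf)$ for all $f\in\cW$ and $j\ge0$.

The functional $\lambda$ is bounded by finitely many seminorms $\|e^{-\beta t}af\|$ with $a$ homogeneous. The value of such a seminorm on $x^j\theta_Rf$ is at most a constant times
$$\sup_{t\in\BR}\bigl|e^{(2\pi bj-\beta)t}\,\theta(t+R+\gamma)\bigr|\cdot\|af\|.$$
If $\mathrm{Re}(2\pi bj-\beta)>0$ this tends to $0$ as $R\to\infty$. So $\lambda x^j=0$ for large $j$.
\end{proof}

\subsection{Invariance under mutation}
We use Faddeev's quantum dilogarithm $\Phi_b$ \cite{Fad}. Put $c_b=\ii(b+b^{-1})/2$ and $Z_b=c_b+\ii b\BN+\ii b^{-1}\BN$, where $0\in\BN$. For $b^2\notin\BQ$ the function $\Phi_b$ is meromorphic, with simple poles on $Z_b$ and simple zeros on $-Z_b$. It satisfies
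\begin{equation}\label{eq.Phi}
\Phi_b(z-\ii b^{\pm1}/2)=(1+e^{2\pi b^{\pm1}z})\,\Phi_b(z+\ii b^{\pm1}/2).
\end{equation}
In horizontal strips it tends to $1$ as $\mathrm{Re}\,z\to-\infty$, and is asymptotic to a constant times $e^{\ii\pi z^2}$ as $\mathrm{Re}\,z\to\infty$. In particular $\Phi_b^{\pm1}$ are bounded on $\BR$.

\begin{proposition}\label{prop.mut}
If $s$ and $s'$ are related by a mutation, then $\cD_s\cong\cD_{s'}$ as modules over $\cS$ and $\tilde\cS$.
\end{proposition}
\begin{proof}
Let $C$ be the localization of $\cS$ at the variables common to the two seeds. Their exponents span $X^\perp$. The algebra $C$ contains
$$y=x^Y,\qquad y'=x^{-Y}+x^{X-Y}.$$
It lies in $T_s\cap T_{s'}$, which is generated by $y$, $y'$ and the common monomials. So $C$ is exactly this algebra. In $T_{s'}$ the same two elements are $y=x^Y+x^{X+Y}$ and $y'=x^{-Y}$. The dual algebra $\tilde C$ has the same description with $X/d$ and $Y/d$, where $d=\omega(X,Y)$.

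Put $\beta=b\sqrt d$. Choose Darboux coordinates with $\hat X=\sqrt d\,z_1$ and $\hat Y=\sqrt d\,\partial_1/2\pi\ii$. For the seed $s$, and suppressing the other coordinates,
$$(yf)(z_1)=f(z_1-\ii\beta),\qquad(y'f)(z_1)=(1+e^{\ii\pi\beta^2}e^{2\pi\beta z_1})f(z_1+\ii\beta).$$
The dual operators are obtained by replacing $\beta$ with $\beta^{-1}$.

\emph{Step 1: the localized algebras.} Let $\cM_\pm$ be the space of meromorphic functions on $\BC^n$ which have at most simple poles on the hyperplanes $z_1\in\pm Z_\beta$ and satisfy the following condition. In each tube, after the finitely many poles there are cleared by linear factors, the function decays faster than any exponential. We claim that $\cW_s(C,\tilde C)=\cM_+$, with the generators acting by their pointwise formulas.

These formulas preserve $\cM_+$. They agree with the action in $\cE^\times$ by a shift of contour, because the poles crossed by the shift in $y'$ are cancelled by its factor. Hence $\cM_+\subset\cW_s(C,\tilde C)$.

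Conversely, let $f\in\cW_s(C,\tilde C)$. We have $y'^k=y^{-k}p_k$, where
$$p_k=\prod_{j=0}^{k-1}\bigl(1+e^{-\ii\pi(2j+1)\beta^2}e^{2\pi\beta z_1}\bigr).$$
So $p_kf$ stays in $L^2$ under $y^{\pm k}$ times any common monomial. By the Paley--Wiener theorem it is holomorphic and rapidly decaying for $|\mathrm{Im}\,z_1|<k\,\mathrm{Re}\,\beta$.

The zeros of $p_k$ are simple and lie in $c_\beta+\ii\beta\BN+\ii\beta^{-1}\BZ$. The dual operators show in the same way that the poles of $f$ lie in $c_\beta+\ii\beta\BZ+\ii\beta^{-1}\BN$. As $\beta^2\notin\BQ$, they lie in $Z_\beta$. This proves the claim.

Similarly $\cW_{s'}(C,\tilde C)=\cM_-$. Multiplication by $\Phi^{-1}$, where $\Phi=\Phi_\beta(z_1)$, maps $\cM_+$ bijectively to $\cM_-$. By \eqref{eq.Phi} it intertwines the two actions of $C\tilde C$.

\emph{Step 2: removing the localization.} Let $f\in\cW_s$ and $a\in\cS\tilde\cS$. Write $a_s$ and $a_{s'}$ for the two actions of $a$. Let $\Theta$ be the product of the operators $e^{-\epsilon\hat v^2}$ over the exponents $v$ of the common variables, with the edges acting first.

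Write $a=\sum_ja^j$, where each $a^j\in C\tilde C$ is a product of common monomials and powers of $y,y',\tilde y,\tilde y'$. Then $\Theta a^j=a^j\Theta_j$ for both actions, where $\Theta_j$ is a product of translated Gaussians. Lemma \ref{lem.loc}(a), applied repeatedly, gives $\Theta_jf\in\cM_+$. All these Gaussians commute with $\Phi$, because each $v$ is orthogonal to $X$. By Step 1,
$$\Theta\,a_{s'}\Phi^{-1}f=\sum_ja^j_{s'}\Phi^{-1}\Theta_jf=\Phi^{-1}\sum_ja^j_s\Theta_jf=\Theta\,\Phi^{-1}a_sf.$$
As $\epsilon\to0$ the operator $\Theta$ tends weakly to the identity of $\cE^\times$. Hence $a_{s'}\Phi^{-1}f=\Phi^{-1}a_sf$, and this lies in $L^2$.

The same argument applies to $\Phi$ with the seeds exchanged. So $\Phi^{-1}:\cW_s\to\cW_{s'}$ is an isomorphism of Fr\'echet modules. Now take duals.
\end{proof}

\subsection{Linear modules}
Let $\ell\subset\BV$ be a rational Lagrangian subspace and $\chi$ a character of $L_G\cap\ell$. Let $N_\chi$ be the left $T_{s,G}$-module induced from $\chi$. It is simple: its weight spaces are one-dimensional and are permuted transitively by the monomials. Let $\cE'$ be the continuous dual of $\cE$.

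\begin{lemma}\label{lem.linear}
The group $\Tor_k^{T_{s,G}}(\cE',N_\chi)$ vanishes for $k\ne n$. For $k=n$ it is a simple right $\tilde T_{s,G^\vee}$-module. It has a basis $\delta_z$ indexed by the linear maps $z:\ell\to\BC$ such that
$$e^{2\pi bz(v)}=\chi(v)\quad\text{for all }v\in L_G\cap\ell,$$
and $\delta_z\tilde x^{v'}=e^{2\pi z(v')/b}\delta_z$ for $v'\in\tilde L_{G^\vee}\cap\ell$.
\end{lemma}
\begin{proof}
Choose a basis $v_1,\dots,v_n$ of $L_G\cap\ell$ and coordinates $z_j=\hat v_j$. The module $N_\chi$ has the Koszul resolution on the commuting elements $f_j=e^{2\pi bz_j}-\chi(v_j)$. The zeros of $f_j$ are simple and form a progression with step $\ii/b$.

Multiplication by $f_n$ is injective on $\cE$, and its image consists of the functions that vanish at these zeros. Restriction to the zeros $\zeta_k$ maps $\cE$ onto the product of copies of the analogous space in $n-1$ variables. Indeed, given functions $g_k$, take $\sum_k\varphi_k(z_n)g_k$ with
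$$\varphi_k(z)=e^{-(z-\zeta_k)^2}\,\frac{e^{2\pi b(z-\zeta_k)}-1}{2\pi b(z-\zeta_k)}\,e^{\mp\ii R_k(z-\zeta_k)}.$$
Here the sign is opposite to that of $\mathrm{Im}\,\zeta_k$. If $R_k$ is large enough, the $k$-th term is as small as we like in any given tube with $|\mathrm{Im}\,z_n|\le|\mathrm{Im}\,\zeta_k|-1$. So the series converges.

By induction the Koszul complex of $\cE$ is exact except at its end, where the cokernel is the product of the values at the common zeros. The dual of an exact complex of Fr\'echet spaces is exact. Hence the Koszul complex of $\cE'$ has homology only in degree $n$, with the evaluations $\delta_z$ as a basis.

The monomial $\tilde x^{v'}$ shifts $z$ by $\pm\ii b^{-1}\omega(\cdot,v')$. The lattice $\tilde L_{G^\vee}$ is dual to $L_G$, and $L_G\cap\ell$ is primitive in $L_G$. So these shifts are transitive on the basis. Different basis vectors have different weights, since $\tau\notin\BQ$. Therefore the module is simple.
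\end{proof}

\section{Handlebodies}\label{sec.handle}

In this section $H$ is a handlebody over which the spin structure extends, and $N=N(H)$.

\subsection{Adapted seeds}
Present $H$ as a ball with $g$ handles. Then $\Sigma$ is a bigon with vertices $p_\pm$, to which the handles are attached at $2g$ feet placed in a row. The $j$-th handle joins feet $2j-1$ and $2j$. Let $\kappa_0,\kappa_1,\dots,\kappa_{2g}=\kappa_\partial$ be the parallel edges from $p_-$ to $p_+$ that separate the feet. By Proposition \ref{prop.norm}(b),
\begin{equation}\label{eq.kappa}
x_\lambda(\kappa_j)\emptyset=\emptyset.
\end{equation}

The $\kappa_j$ cut $\Sigma$ into $g$ annuli, each with two vertices on each boundary circle. Cut each annulus along two edges into two quadrilaterals running along the handle. These are isotopic in $H$ relative to their vertices. Triangulate one of them and decorate its triangles with a fixed word, chosen once and for all. Give the other the mirror decoration. We call the resulting seed \emph{adapted} to $H$.

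By Lemma \ref{lem.connect} all adapted seeds, for all handlebodies, are connected by mutations. We put $\cD=\cD_s$ for one of them. By Proposition \ref{prop.mut} we may compute $\cD$ in any seed connected to it.

\subsection{Integrable modules}
Let $c$ be a simple loop based at the gate, and $\kappa(c)$ the edge from $p_-$ to $p_+$ parallel to it. For the untwisted product, the entries of the matrices of $c$ satisfy the relations of the locally finite part of $U_q$.

After inverting the elements $K_\lambda=x_\lambda(\kappa(c))$, $\lambda\in\Lambda$, this algebra becomes the subalgebra $U^{ev}\subset U_q$ generated by the $K_\lambda^{\pm1}$ and suitably normalized Chevalley generators $E_i,F_i$ \cite[\S7.1]{Jos}. Here $K_\lambda$ acts on a vector of weight $\nu$ by $q^{\pm2(\lambda,\nu)}$. The counit sends the matrices of $c$ to the identity.

\begin{lemma}\label{lem.EF}
Up to a monomial in $\kappa(c)$, each $E_i$ and each $F_i$ is a variable of a seed that contains $\kappa(c)$ and is connected to the adapted seeds. The corresponding dual variable is $\tilde E_i$, respectively $\tilde F_i$, up to a monomial in $\kappa(c)$.
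\end{lemma}
\begin{proof}
Push $c$ to an edge based at $p_+$. It bounds a triangle with $\kappa_0$ and $\kappa(c)$. Reach a triangulation containing this triangle, and consider the rotation with bases $\kappa_0$ and $\kappa(c)$.

With these bases inverted, the algebra of the triangle is spanned by the entries of $c$ that have a highest weight state at one end, times monomials in $\kappa(c)$. These span a Borel part of $U^{ev}$, say the one containing the $E_i$.

The non-diagonal minors on the line $k+l=m+1$ lie on paths of the rotation. Their weights are the roots $w_{k-1}\alpha_{i_k}$, up to a common sign and the action of $w_0$. So every simple root occurs. A multihomogeneous element of the Borel part of weight $\alpha_i$ is $E_i$ times a monomial in the $K_\lambda$. The same position of the path gives $\tilde E_i$. For the $F_i$, push $c$ to $p_-$.
\end{proof}

Fix loops $a_j,b_j$ as in Theorem \ref{thm.GJS}, and let $a_0$ be the loop parallel to $\partial\Sigma$.

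\begin{definition}
An $\cS_G$-module is \emph{integrable} if, for each of the loops $a_0,\dots,a_g$, the $K_\lambda$ act invertibly and the $E_i,F_i$ act locally nilpotently.
\end{definition}

The relation between $E_i$ and $F_i$ is not affected by the twist. It implies, as for $\mathfrak{sl}_2$, that on an integrable module every vector is killed by a product of factors $K_{\alpha_i}-q_i^{2k}$, $k\in\BZ$. So all the $K_\lambda$ act locally finitely, and subquotients of integrable modules are integrable.

For $a_0$, the generalized eigenspaces of the $K_\lambda$ give a grading compatible with $\wt$. Thus an integrable module can be untwisted, and in this subsection and the next we use the untwisted product.

The modules $N$ and $N_G(H)$ are integrable, by Lemmas \ref{lem.ore} and \ref{lem.EF} and Theorem \ref{thm.GJS}(c). For a $g$-tuple $\varepsilon$ of central elements of the simply connected group, let $N^\varepsilon$ be the twist of $N$ by a $\deg$-grading automorphism that multiplies the matrices of $a_j$ by $\varepsilon_j$.

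\begin{lemma}\label{lem.vacuum}
Let $J\ne0$ be an integrable $\cS_G$-module.

(a) If $G$ is simply connected, $J$ contains a non-zero quotient of some $N^\varepsilon$.

(b) Suppose that, for each of $a_1,\dots,a_g$, all joint eigenvalues of the $K_\lambda$ on $J$ have the form $q^{2(\lambda,\nu)}$ with $\nu\in\Lambda$. Then $J$ contains a non-zero quotient of $N_G(H)$.
\end{lemma}
\begin{proof}
Consider first $a_1$. A weight vector of $J$ generates a weight module over $U^{ev}$ on which the $E_i,F_i$ are locally nilpotent. By complete reducibility \cite[\S6.3]{Lus}, $J$ contains a simple $U^{ev}$-module $J_0$, which is some $V_\mu$ twisted by a central element $\varepsilon_1$. In case (a) we have $\mu\in\Lambda$ automatically. In case (b) the hypothesis gives $\mu\in\Lambda$ and $\varepsilon_1=1$.

Color $b_1$ by $U=V_\mu^*$, and rewrite \eqref{eq.AB} as
$$B_1\,(R_{12}A_2R_{21})=(R_{21}^{-1}A_2R_{21})\,B_1.$$
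The matrix $R_{12}A_2R_{21}$ defines the tensor product action on $U\ot J_0$. So it acts as $\varepsilon_1$ on some non-zero vector. Since $B_1$ is invertible, the matrix $R_{21}^{-1}A_2R_{21}$ acts as $\varepsilon_1$ on a non-zero vector $\sum_ku_k\ot\xi_k\in U\ot J$.

Take the $u_k$ to be linearly independent weight vectors. The matrix $R_{21}$ is triangular with invertible diagonal. Looking at a term with $\xi_k\neq0$ and $u_k$ of extreme weight, we find that $A$ acts on $\xi_k$ as $\varepsilon_1$.

By Theorem \ref{thm.GJS}(b), the space of vectors on which $A$ acts as $\varepsilon_1$ is stable under the matrices of the other handles. Repeat the argument inside it with $a_2$, and so on. We obtain a non-zero vector on which each $a_j$ acts as $\varepsilon_j$. Now apply Theorem \ref{thm.GJS}(c).
\end{proof}

It follows that $N$ is simple. Indeed, the closed curves $a_j$ act on the Peter--Weyl components of $N$ by the Casimir eigenvalues of their colors. So the only vectors on which all $a_j$ act as central elements are the multiples of $\emptyset$. By the proof of Lemma \ref{lem.vacuum}, every non-zero submodule contains such a vector.

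\subsection{Localization to an adapted seed}
For an $\cS_G$-module $J$ and a seed $s$, put $J_s=T_{s,G}\ot_{\cS_G}J$.

\begin{proposition}\label{prop.adapted}
Let $s$ be adapted to $H$.

(a) $N_G(H)_s\cong N_\chi$ for a rational Lagrangian $\ell$ that contains the exponents of all the $x_\lambda(\kappa_j)$, and a character $\chi$ that is trivial on them.

(b) If $J\ne0$ is integrable, then $J_s\ne0$.
\end{proposition}
\begin{proof}
(a) Multiply each variable by edges so that it lies in $\cS$, and let $x$ be the result. Then $x^k$ is a non-zero diagram in one of the quadrilaterals. In $N$ it is a single strand through the handle, whose states are obtained by evaluating the two ends of the diagram on highest and lowest weight vectors. By (E) this is a non-zero matrix coefficient, so $x^k\emptyset\ne0$.

The $x$-torsion of $N$ is a submodule and $N$ is simple. Hence all variables act injectively, and $N$ embeds in its localization.

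Let $x$ be a variable on a diagonal or inside a triangle, again with its denominators cleared, and let $x'$ be its mirror image. By (E), each spans its graded piece of the algebra of its triangle, because extremal weight spaces are one-dimensional. The two triangles are isotopic in $H$. So $x\emptyset$ is a non-zero multiple of $x'\emptyset$.

Let $\ell$ be spanned by the differences of the exponents of mirror variables, together with the exponents on $\kappa_1,\dots,\kappa_{2g}$. Each handle contributes $r+2(m-r)$ differences and $2r$ further vectors, so $\dim\ell=n$. By the above and \eqref{eq.kappa}, $\emptyset$ is an eigenvector in the localization for all monomials with exponents in $L\cap\ell$. These monomials must therefore commute, and $\ell$ is Lagrangian.

The module $N_G(H)_s$ is non-zero and generated by $\emptyset$. So it is a non-zero quotient of a simple module $N_\chi$. The twist by $\sigma$ does not affect this description, and the $\kappa_j$ have weight zero.

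(b) If $G$ is simply connected, $J$ contains some $N^\varepsilon$, by Lemma \ref{lem.vacuum}(a) and simplicity. The localization of $N^\varepsilon$ is non-zero by (a).

In general, $J$ is a direct summand of $J'=\cS\ot_{\cS_G}J$, and $J'$ is integrable by Lemma \ref{lem.ore}. So its localization $T_s\ot_{T_{s,G}}J_s$ is non-zero, and hence $J_s\neq 0$.
\end{proof}

Localization is exact. So Proposition \ref{prop.adapted} shows that an integrable module with simple localization is itself simple, and embeds in its localization. In particular $N_G(H)$ is simple. By reflection, all of this holds for right modules too.

\subsection{Duality for handlebodies}
\begin{theorem}\label{thm.dual}
Let $\tau\notin\BQ\cup(-\infty,0]$, and suppose the spin structure extends over $H$. Then
$$\Tor_k^{\cS_G}(\cD,N_G(H))\cong\begin{cases}\tilde N^r_{G^\vee}(H),&k=n,\\0,&k\ne n,\end{cases}$$
as right $\tilde\cS_{G^\vee}$-modules. The same holds with $(G,\tau)$ and $(G^\vee,1/\tau)$ exchanged.
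\end{theorem}
\begin{proof}
The construction of $\cD$ is symmetric in the two sides, so it suffices to prove the first statement. Let $J_k$ be the $k$-th $\Tor$ group. Suppose $x$ is a variable in a seed connected to the adapted ones, and $\tilde x$ is its dual. Ore localizations are flat, so Lemma \ref{lem.loc}(b) and Proposition \ref{prop.mut} give
\begin{equation}\label{eq.transfer}
J_k[\tilde x^{-1}]\cong\Tor_k^{\cS_G}\bigl(\cD,\,N_G(H)[x^{-1}]\bigr).
\end{equation}
Here the variables are inverted in succession, each lying in the algebra obtained by inverting the earlier ones. We replace them by powers that lie in the algebras of $G$ and $G^\vee$.

Apply \eqref{eq.transfer} to the seeds of Lemma \ref{lem.EF} for the loops $a_0,\dots,a_g$. The $K_\lambda$ are invertible on $N_G(H)$, so the $\tilde K_\lambda$ are invertible on $J_k$. Inverting $E_i$ or $F_i$ kills $N_G(H)$, so $\tilde E_i$ and $\tilde F_i$ are locally nilpotent on $J_k$. Thus every $J_k$ is integrable.

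Now invert all variables of an adapted seed $s$. This turns $\cD$ into $\cE'$, and by Proposition \ref{prop.adapted}(a),
$$(J_k)_s\cong\Tor_k^{T_{s,G}}(\cE',N_\chi).$$
By Lemma \ref{lem.linear} this is zero for $k\ne n$ and simple for $k=n$. By Proposition \ref{prop.adapted}(b), $J_k=0$ for $k\ne n$, while $J_n$ is simple and embeds in $(J_n)_s$.

It remains to check the hypothesis of Lemma \ref{lem.vacuum}(b). For $1\le j\le g$ choose the adapted seed so that $\kappa_1=\kappa(a_j)$. Let $v(\lambda)\in\ell$ be the exponent of $x_\lambda(\kappa_1)$. For $\lambda\in\Lambda$ it lies in $L_G$, and $\chi(v(\lambda))=1$.

So each basis vector $\delta_z$ of Lemma \ref{lem.linear} satisfies $bz(v(\lambda))\in\ii\BZ$ for all $\lambda\in\Lambda$. That is, $z(v(\lambda))=\ii b^{-1}(\lambda,\nu)$ for some $\nu\in\Lambda^\vee$. For $\lambda\in\Lambda^\vee$ the element $\tilde K_\lambda$ therefore acts on $\delta_z$ by
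$$e^{2\pi z(v(\lambda))/b}=e^{2\pi\ii(\lambda,\nu)/\tau}=\tilde q^{\,2(\lambda,\nu)}.$$
By Lemma \ref{lem.vacuum}(b), $J_n$ contains a non-zero quotient of $\tilde N^r_{G^\vee}(H)$. Both modules are simple, so they are isomorphic.
\end{proof}

\section{Closed 3-manifolds}

\subsection{Langlands duality}
\begin{theorem}\label{thm.main}
For every closed connected oriented 3-manifold $M$ and every $\tau\in\BC\setminus\BQ$ there is an isomorphism $\Sk_{G,\tau}(M)\cong\Sk_{G^\vee,-1/\tau}(M)$.
\end{theorem}
\begin{proof}
Let $\overline M$ be $M$ with the opposite orientation. Reflection gives $\Sk_{G,\tau}(\overline M)\cong\Sk_{G,-\tau}(M)$. So we may assume that $\tau$ is not a negative real number.

Choose a Heegaard splitting of positive genus, with $H_1$ below $\Sigma$ and the mirror image of $H_2$ above. Every oriented 3-manifold has a spin structure. Its restriction to $\Sigma$ extends over both handlebodies, and we use it to define $\cD$.

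The actions of $\cS_G$ and $\tilde\cS_{G^\vee}$ on $\cD$ commute. So we can form
$$\cD\ot^L_{\cS_G\ot\tilde\cS_{G^\vee}}\bigl(N_G(H_1)\ot\tilde N_{G^\vee}(H_2)\bigr)$$
and compute it one factor at a time, in either order. By Theorem \ref{thm.dual}, its homology in degree $n+k$ is
\begin{equation}\label{eq.tor}
\Tor_k^{\cS_G}\bigl(N^r_G(H_2),N_G(H_1)\bigr)\cong\Tor_k^{\tilde\cS_{G^\vee}}\bigl(\tilde N^r_{G^\vee}(H_1),\tilde N_{G^\vee}(H_2)\bigr).
\end{equation}
Take $k=0$. By Theorem \ref{thm.GJS}(a) the left side is $\Sk_{G,\tau}(M)$. The right side is $\Sk_{G^\vee,1/\tau}(\overline M)\cong\Sk_{G^\vee,-1/\tau}(M)$.
\end{proof}

\begin{remark}
Equation \eqref{eq.tor} holds for all $k$. Thus the duality also holds for the derived skein modules of a Heegaard splitting considered in \cite[Remark 1]{GJS}.
\end{remark}

\subsection{Independence of the parameter}
We recall two results of transcendence theory \cite{Lan}. By the Gelfond--Schneider theorem, $e^{\ii\pi\beta}$ is transcendental when $\beta$ is algebraic and irrational. The six exponentials theorem says that if $x_1,x_2$ and $y_1,y_2,y_3$ are two $\BQ$-linearly independent families of complex numbers, then at least one $e^{x_jy_k}$ is transcendental.

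\begin{theorem}\label{thm.const}
The dimension of $\Sk_{G,\tau}(M)$ is finite and independent of $\tau\in\BC\setminus\BQ$. It is the same for $G$ and $G^\vee$.
\end{theorem}
\begin{proof}
Choose an integer $D>0$ such that the categories of both groups are defined over $\BQ(q^{1/D})$. If $q$ is transcendental, the skein module is obtained from the generic one by a field extension. Its dimension is then a finite number $d_G(M)$ \cite{GJS}.

Let $\tau\notin\BQ$ and $\tau_k=\tau+2Dk$. The skein modules at $\tau$ and at $\tau_k$ are the same. Put $y_k=-\ii\pi/\tau_k$. We claim that $e^{y_k}$ is transcendental for some $k\in\{1,2,3\}$.

If $\tau$ is algebraic, this follows from the Gelfond--Schneider theorem. If $\tau$ is transcendental, then $y_1,y_2,y_3$ are linearly independent over $\BQ$, and so are $1,\tau$. Moreover $\tau y_k=-\ii\pi-2Dky_k$. If all three $e^{y_k}$ were algebraic, then all three $e^{\tau y_k}$ would be algebraic too. This contradicts the six exponentials theorem.

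For such a $k$, Theorem \ref{thm.main} gives
$$\dim\Sk_{G,\tau}(M)=\dim\Sk_{G,\tau_k}(M)=\dim\Sk_{G^\vee,-1/\tau_k}(M)=d_{G^\vee}(M).$$
This holds for every $\tau\notin\BQ$. Taking $q$ transcendental gives $d_G(M)=d_{G^\vee}(M)$.
\end{proof}

\end{document}
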